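\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E\,}
\newcommand{\A}{\mathbf A}
\newcommand{\B}{\mathbf B}
\newcommand{\F}{\mathbf F}
\newcommand{\G}{\mathbf G}
\newcommand{\I}{\mathbf I}
\newcommand{\J}{\mathbf J}
\newcommand{\M}{\mathbf M}
\newcommand{\U}{\mathbf U}
\newcommand{\V}{\mathbf V}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\Z}{\mathbf Z}
\newcommand{\e}{\mathrm e}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{\bf Universality of Spectra of Rational Functions\\ of Independent Random Matrices:\\ A Necessary and Sufficient Condition}
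\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study matrix-valued functions of random matrices with independent entries. The functions satisfy a rank condition and are rational of bounded degree along directions of rank one. They include all rational expressions of bounded length in the random matrices, their adjoints and arbitrary deterministic matrices. We prove that their singular value distributions are universal under Lindeberg's condition, and we determine when their eigenvalue distributions are universal. No bounds on derivatives, coefficients or small singular values are assumed. For i.i.d.\ real entries of finite variance, eigenvalue universality holds for the whole class if and only if the entry law has no atoms.
\end{abstract}

\section{Introduction}

A recurring theme in Random Matrix Theory is that the spectrum of a large matrix with independent entries depends asymptotically on only two moments of these entries. The basic non-Hermitian instance is the circular law, which goes back to Girko \cite{Girko} and was established under a second moment assumption by Tao and Vu \cite{TV}. Tao and Vu also proved universality in the presence of a deterministic summand. Bordenave \cite{Bord} allowed deterministic factors as well, under assumptions on their singular values.

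G\"otze, K\"osters and Tikhomirov \cite{GKT} considered general functions
$$\F=\mathbb F(\X^{(1)},\dots,\X^{(m)})$$
of independent random matrices. Their Theorem 3.2 gives universality of the singular value distribution under Lindeberg's condition, a rank condition, and bounds on the derivatives of certain traces of resolvents. Their Theorem 4.4 gives universality of the eigenvalue distribution under three further conditions $(C0)$, $(C1)$, $(C2)$, which control the large, the smallest and the moderately small singular values of $\F-\alpha\I$. These conditions must be checked for each function separately. This was done for products of matrices and inverses in \cite{GKT}, and for sums of such products in \cite{KT}.

More recent work concerns a fixed non-commutative polynomial with scalar coefficients. For Ginibre matrices, convergence of the eigenvalue distribution to the Brown measure was proved by Cook, Guionnet and Husson \cite{CGH} in degree two and by Han \cite{Han1} in every degree. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} allowed adjoints. Han \cite{Han2} then extended this to i.i.d.\ and Wigner matrices whose entries have bounded densities and $2+\varepsilon$ moments. For self-adjoint rational expressions in matrices with a limiting joint distribution, see \cite{CMMPY}.

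In this paper we return to general functions. We keep the rank condition of \cite{GKT}, and we replace all other assumptions on $\mathbb F$ by an algebraic one: its entries are rational of bounded degree along directions of rank one. We call such functions \emph{admissible} (Definition \ref{def:adm}). Every expression of bounded length formed from the random matrices and from deterministic matrices by sums, products, adjoints, transposes and inverses is admissible. The deterministic matrices are arbitrary. They need not converge or be bounded, and they may be singular or as ill-conditioned as we please. Our results are as follows.
\begin{itemize}
\item Singular value distributions of admissible functions are universal under Lindeberg's condition (Theorem \ref{thm:sv}).
\item Let the second moments be uniformly integrable, as in the applications to eigenvalues in \cite{GKT}; somewhat less suffices. For real entries, eigenvalue distributions are universal for all admissible functions \emph{if and only if}
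\begin{equation}\label{eq:real}
\lim_{n\to\infty}\max_{j,k}\sup_a\Pr\{|X_{jk}-a|\le \e^{-\varepsilon n}\}=0\qquad\text{for all }\varepsilon>0 .
\end{equation}
For complex entries, real algebraic curves take the place of points (Theorem \ref{thm:ev}). Conditions $(C0)$--$(C2)$ are not needed.
\item If this criterion fails, a given admissible function still has a universal eigenvalue distribution under subexponential versions of $(C0)$ and $(C1)$ alone (Theorem \ref{thm:ev2}).
\end{itemize}

In this generality $\F-\alpha\I$ may have exponentially small singular values for an open set of $\alpha$, and the limit need not be the Brown measure. Both happen already for a nilpotent Jordan block. We therefore make no attempt to bound small singular values. We prove instead that
\begin{equation}\label{eq:key}
\frac1n\log|P(\X)|-\frac1{2n}\log\E|P(\Y)|^2\to0\quad\text{in probability},
\end{equation}
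where $\Y$ is Gaussian and $P\ne0$ is \emph{any} polynomial of bounded degree along directions of rank one (Theorem \ref{thm:log}). The total degree of $P$ may be of order $n$. The proof has two steps.

In the first step we regularize $\log|P|$ by means of a Hilbert norm of the Taylor expansion of $P$. The norm comes from the Borel--Weil construction on the Grassmannian and is classical; compare \cite{FK}. The regularized logarithm has derivative bounds like those of $\log\det(\X\X^*+\eta^2\I)$. So Lindeberg's replacement method applies, as in \cite{Chat,GKT}.

In the second step we remove the regularization one row at a time. We show that few rows can cause a large loss, and we expose the rows in an adaptive order which postpones these. A polynomial of bounded degree remains, and only here is \eqref{eq:real} used. Exposure of rows goes back to Koml\'os \cite{Kom}, and we use decoupling as in \cite{CTV}. Anti-concentration of the determinant as a polynomial in the entries is also a main tool in \cite{Han2}, where it yields least singular value bounds for fixed linear pencils.

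Our theorems compare $\X$ with Gaussian matrices; they do not identify the Gaussian limit, which need not exist. Unlike \cite{GKT}, we require complex entries to have non-degenerate covariances. Section \ref{sec:app} contains applications, and examples showing that this and our other assumptions cannot simply be omitted.

\section{General Framework}

Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, identified with $\mathbb R^\beta$, where $\beta=1$ or $2$. For each $n$, let $\X=(X_{jk})$ be an $n\times n$ matrix with independent centered entries in $\mathbb K$, whose laws may depend on $j,k,n$. We assume throughout that their $\beta\times\beta$ covariance matrices satisfy
\begin{equation}\label{eq:cov}
\kappa\I\le\operatorname{Cov}(X_{jk})\le\kappa^{-1}\I
\end{equation}
for a fixed $\kappa\in(0,1)$. Let $\Y$ be a matrix on the same probability space with independent centered Gaussian entries having the same covariances.

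It is enough to treat one square matrix. A tuple of independent rectangular matrices with comparable dimensions may be placed in disjoint blocks of a larger matrix, whose other entries are taken to be independent Gaussians. Normalizing factors such as $n^{-1/2}$ are absorbed in the function $\mathbb F$.

For a polynomial $q$ with complex coefficients, let $[q]$ be the largest modulus of a coefficient. We shall refer to three conditions.
\begin{itemize}
\item[(L)] For every $\tau>0$, \ $L_n(\tau):=n^{-2}\sum_{j,k}\E|X_{jk}|^2\,\mathbb I\{|X_{jk}|>\tau\sqrt n\}\to0$.
\item[(ND)] For all $j,k,n$ and all unit vectors $u\in\mathbb R^\beta$, \ $\Pr\{|\langle u,X_{jk}-X_{jk}'\rangle|\ge\kappa\}\ge\kappa$, where $X'_{jk}$ is an independent copy of $X_{jk}$.
\item[(AC)] For every $l\ge1$ and $\varepsilon>0$,
$$\pi_n(l,\varepsilon):=\max_{j,k}\sup_q\Pr\{|q(X_{jk})|\le\e^{-\varepsilon n}\}\to0,$$
where $q$ runs over the polynomials on $\mathbb R^\beta$ of degree at most $l$ with $[q]=1$.
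\end{itemize}

\begin{rem}\label{rem:cond}
If the $|X_{jk}|^2$ are uniformly integrable, then (L) holds, and so does (ND) with a smaller $\kappa$. For real entries, factorization of $q$ shows that (AC) is equivalent to \eqref{eq:real}. If all entries are copies of a fixed variable $\xi$, then (AC) holds if and only if $\Pr\{q(\xi)=0\}=0$ for all polynomials $q\ne0$. This follows from Fatou's lemma and the compactness of the set of $q$ in (AC). The matrix $\Y$ satisfies all three conditions, again with a smaller $\kappa$.
\end{rem}

\begin{defn}\label{def:adm}
Let $\mathcal P_d$ be the space of complex polynomials $P$ in the real coordinates of $\mathbb K^{n\times n}$ such that $P(\A+t\B)$ has degree at most $d$ in $t\in\mathbb R$ whenever $\rank\B=1$. A matrix-valued function $\mathbb F$ is \emph{admissible of order $d$} if its entries are quotients of elements of $\mathcal P_d$ by a common denominator $Q\in\mathcal P_d\setminus\{0\}$, and
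\begin{equation}\label{eq:rank}
\rank\{\mathbb F(\A)-\mathbb F(\A')\}\le d\,\rank\{\A-\A'\}\qquad\text{whenever }Q(\A)Q(\A')\ne0 .
\end{equation}
\end{defn}

An \emph{admissible sequence} consists of one function for each $n$, all admissible of the same order $d$, whose values have $p=p(n)$ rows with $\kappa n\le p\le n/\kappa$. The functions for different $n$ need not be related. We write $\F_\X=\mathbb F(\X)$, and say that $\F_\X$ is \emph{defined} if $Q(\X)\ne0$. The matrix $\F_\Y$ is defined almost surely.

\begin{lem}\label{lem:minors}
If $\mathbb F$ is admissible of order $d$, then $Q^d$ times any minor of $\mathbb F$ belongs to $\mathcal P_{d^2}$.
\end{lem}

\begin{proof}
Let $R$ be this product, let $Q(\A)\ne0$, and let $\rank\B=1$. The matrix $\mathbf D(t)=\mathbb F(\A+t\B)-\mathbb F(\A)$ has rank at most $d$, and the entries of $Q(\A+t\B)\mathbf D(t)$ are polynomials of degree at most $d$. A minor of $\mathbb F(\A)+\mathbf D(t)$ is a linear combination, with constant coefficients, of minors of $\mathbf D(t)$ of order at most $d$. Hence $R(\A+t\B)$ is a polynomial of degree at most $d^2$. Thus the derivative of order $d^2+1$ of the rational function $R$ vanishes in every direction of rank one. The coordinate directions show that $R$ is a polynomial, and the claim follows.
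\end{proof}

Throughout, $n$ is sufficiently large, and $C,c>0$ are constants depending only on $d$ and $\kappa$. ``With high probability'' means with probability tending to one. We write $\|\cdot\|_1$ for the nuclear norm, $\|\cdot\|_2$ for the Frobenius norm and $|\cdot|_\infty$ for the largest modulus of a coordinate.

\section{Regularized Logarithms of Polynomials}\label{sec:reg}

We identify $\mathbb K^{n\times n}$ with $\mathbb R^{n\times\beta n}$, by $\A\mapsto(\re\A,\im\A)$ in the complex case, and extend polynomials to $\mathbb C^{n\times\beta n}$. An \emph{entry} thus consists of $\beta$ \emph{coordinates} in the same row. Let $\mathcal V_d$ be the space of polynomials on $\mathbb C^{n\times\beta n}$ of degree at most $d$ along all complex directions of rank one. Real matrices of rank one are Zariski dense among the complex ones, so $\mathcal P_d\subset\mathcal V_d$. The space $\mathcal V_d$ is stable under translations, dilations, differentiation and the substitution of constants for rows.

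A \emph{weight vector} is a polynomial which is homogeneous in each row and in each column; the list of these degrees is its \emph{weight}. Write $\partial_{jk}$ for the partial derivatives and $\partial_\B=\sum B_{jk}\partial_{jk}$. The next lemma is proved in Appendix \ref{app:norm}.

\begin{lem}\label{lem:norm}
The space $\mathcal V_d$ is spanned by the products of $d$ minors, the empty minor being $1$. In particular, its elements have degree at most $dl$ along directions of rank $l$. It carries a Hilbert norm $\|\cdot\|$ such that
\begin{itemize}
\item[(i)] $\|1\|=1$, and weight vectors of different weights are orthogonal;
\item[(ii)] $\|\partial_\B\psi\|\le d\,\|\B\|_1\|\psi\|$;
\item[(iii)] $\sum_{j,k}\|\partial_{jk}\psi\|^2\ge d^{-1}r^2\|\psi\|^2$ if $\psi$ is homogeneous of degree $r$.
\end{itemize}
\end{lem}

Iterating (iii), we obtain for $\psi$ homogeneous of degree $r$
\begin{equation}\label{eq:iter}
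\|\psi\|^2\le\frac{d^r}{(r!)^2}\sum_{j_1,k_1,\dots,j_r,k_r}|\partial_{j_1k_1}\cdots\partial_{j_rk_r}\psi|^2 .
\end{equation}

From now on $P=P^{(n)}$ is a sequence of non-zero elements of $\mathcal V_d$. Let $P_r(\A,\Z)$ be the part of $P(\A+\Z)$ of degree $r$ in $\Z$. Put $\Lambda(P)=\frac12\log\E|P(\Y)|^2$ and
$$f_\eta(\A)=\log\|P(\A+\eta\,\cdot\,)\|=\tfrac12\log\sum_{r=0}^{dn}\eta^{2r}\|P_r(\A,\cdot)\|^2,\qquad\eta>0 .$$
This is a convex non-decreasing function of $\log\eta$. Replacing $\A$ by $\A+\B$ applies the operator $\exp(\eta^{-1}\partial_\B)$ to $P(\A+\eta\,\cdot\,)$. Hence, by (i) and (ii), for all complex $\A,\B$,
\begin{equation}\label{eq:lip}
\log|P(\A+\B)|\le f_\eta(\A+\B)\le f_\eta(\A)+d\|\B\|_1/\eta .
\end{equation}
For the same reason, the real partial derivatives of order $l$ of $\e^{2f_\eta}$ are bounded by $(2d/\eta)^l\e^{2f_\eta}$. So those of $f_\eta$ are bounded by $C\eta^{-l}$ for $l=1,2,3$.

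Let $\mathbf W$ have independent entries, and let $\G$ have independent Gaussian entries with the same means and covariances. Replace the entries one at a time and expand to second order about their means. This gives
\begin{equation}\label{eq:lind}
|\E f_\eta(\mathbf W)-\E f_\eta(\G)|\le C\sum_{j,k}\E\big(\omega(W_{jk}-\E W_{jk})+\omega(G_{jk}-\E G_{jk})\big),
\end{equation}
where $\omega(x)=\min\{|x/\eta|^2,|x/\eta|^3\}$.

Suppose that the covariances of the entries of $\G$ are at most $C\I$; they may be degenerate. Put $u_r=\E\|P_r(\G,\cdot)\|^2$. By \eqref{eq:lip}, $f_\eta$ has Lipschitz constant $d\sqrt n/\eta$ in the Frobenius norm. Gaussian concentration \cite{BLM} therefore yields
\begin{equation}\label{eq:gauss}
0\le\tfrac12\log\sum_r\eta^{2r}u_r-\E f_\eta(\G)\le Cn/\eta^2 .
\end{equation}
Moreover, $\partial_{jk}P_r(\A,\cdot)$ is the derivative of $P_{r-1}(\A,\cdot)$ with respect to $A_{jk}$. The latter is a $\mathcal V_d$-valued polynomial of degree at most $dn$ in $\A$. Its expansion in Hermite polynomials gives
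\begin{equation}\label{eq:herm}
{\sum_{j,k}}'\,\E\|\partial_{jk}P_r(\G,\cdot)\|^2\le Cn\,u_{r-1},
\end{equation}
where the sum is over the coordinates of those entries whose covariance is at least $c\I$.

\begin{prop}\label{prop:coarse}
Assume (L). For every fixed $\varepsilon>0$, with high probability,
$$|f_{\varepsilon\sqrt n}(\X)-\Lambda(P)|\le C\varepsilon n .$$
\end{prop}

\begin{proof}
Let $\eta=\varepsilon\sqrt n$ and $\G=\Y$. By (iii) and \eqref{eq:herm}, $r^2u_r\le Cnu_{r-1}$. Hence $u_r\le(Cn)^ru_0/(r!)^2$, and
$$u_0\le\sum_r\eta^{2r}u_r\le \e^{C\eta\sqrt n}u_0,\qquad u_0=\e^{2\Lambda(P)} .$$
By \eqref{eq:gauss}, $|\E f_\eta(\Y)-\Lambda(P)|\le C\varepsilon n+C\varepsilon^{-2}$. For $\mathbf W=\X$ and any $\tau>0$, the right-hand side of \eqref{eq:lind} is at most $Cn(\varepsilon^{-2}L_n(\tau)+\varepsilon^{-3}(\tau+n^{-1/2}))$. So it is $o(n)$. Finally, the Efron--Stein inequality and \eqref{eq:lip} give $\operatorname{Var}f_\eta(\X)\le Cn/\varepsilon^2$.
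\end{proof}

The next estimate allows us to pass to much smaller $\eta$ without assuming higher moments.

\begin{prop}\label{prop:fine}
Assume (ND), and put $\eta_0=n^{3/8}$. For $\eta_0\le\eta\le\sqrt n$,
$$\E\big(f_\eta(\X)-f_{\eta_0}(\X)\big)\le C\eta\sqrt n .$$
\end{prop}

\begin{proof}
Let $\delta=\min\{\kappa/4,1/(8d^3)\}$. By Chebyshev's inequality there is a constant $M$ with $\Pr\{|X_{jk}|>M\}\le\delta$. Call an entry \emph{large} if its modulus exceeds $M$, and let $\Omega$ be the set of coordinates of the large entries. By (ND), an entry conditioned not to be large has covariance at least $\frac14\kappa^3\I$.

Put $r_0=\lceil\sqrt n\rceil$. Consider the event that
\begin{equation}\label{eq:mask}
|\Omega\cap(S\times T)|\le r^2/(2d^3)\qquad\text{whenever } r\ge r_0,\ |S|\le r,\ |T|\le r .
\end{equation}
Such a rectangle meets at most $r^2$ entries. By Hoeffding's inequality, more than $2\delta r^2$ of them are large with probability at most $\e^{-2\delta^2r^2}$. There are at most $(3n)^{2r}$ rectangles, so \eqref{eq:mask} fails with probability at most $n^{-2}$. Since $0\le f_\eta-f_{\eta_0}\le dn\log n$, this case contributes at most $1$ to the expectation.

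Now condition on the positions and values of the large entries, and assume \eqref{eq:mask}. The entries remain independent. Let $\G$ be the Gaussian matrix with their conditional means and covariances. A weight vector $\psi$ of degree $r\ge r_0$ involves at most $r$ rows and $r$ columns. So (ii) and \eqref{eq:mask} give
$$\sum_{(j,k)\in\Omega}\|\partial_{jk}\psi\|^2\le\frac{r^2}{2d}\|\psi\|^2 .$$
Each $\partial_{jk}$ sends different weights to different weights. By (i), the inequality therefore holds for all homogeneous $\psi$ of degree $r$. Subtracting it from (iii) and using \eqref{eq:herm}, we get $r^2u_r\le Cnu_{r-1}$ for $r\ge r_0$. Consequently,
$$\sum_r\eta^{2r}u_r\le \e^{C\eta\sqrt n}\sum_{r\le r_0}\eta^{2r}u_r\le \e^{C\eta\sqrt n}\,n^{r_0}\sum_r\eta_0^{2r}u_r .$$
Apply \eqref{eq:gauss} and \eqref{eq:lind} at both $\eta$ and $\eta_0$. The conditional expectation of $f_\eta(\X)-f_{\eta_0}(\X)$ is then at most
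$$C\big(\eta\sqrt n+r_0\log n+n\eta_0^{-2}+n^2\eta_0^{-3}\big).$$
Since $n^2\eta_0^{-3}=\eta_0\sqrt n=n^{7/8}$, this is at most $C\eta\sqrt n$.
\end{proof}

For $t>0$ let $N(\A,t)=\max\{|P(\A+\Z)|:\Z\in\mathbb C^{n\times\beta n},\ |\Z|_\infty\le t\}$. From now on $\rho=n^{-2}$.

\begin{cor}\label{cor:N}
Under (ND), uniformly in $P$,
\begin{equation}\label{eq:order}
\E\log\frac{N(\X,\e\rho)}{N(\X,\rho)}\le Cn^{7/8}\log n .
\end{equation}
If (L) holds too, then for every $\varepsilon>0$ we have $\log N(\X,\rho)\ge\Lambda(P)-\varepsilon n$ with high probability.
\end{cor}

\begin{proof}
By \eqref{eq:iter} and Cauchy's inequality,
$$\|P_r(\A,\cdot)\|^2\le(d\beta n^2)^r[P_r(\A,\cdot)]^2\le(d\beta n^2)^r\rho^{-2r}N(\A,\rho)^2 .$$
Thus $f_{\eta_1}(\A)\le\log N(\A,\rho)+1$ for $\eta_1=n^{-4}$. Put $\Delta=f_{\e\eta_0}(\X)-f_{\eta_0}(\X)$. Convexity in $\log\eta$ and \eqref{eq:lip} give
$$f_{\eta_0}(\X)-5\Delta\log n-1\le\log N(\X,\rho)\le\log N(\X,\e\rho)\le f_{\eta_0}(\X)+C .$$
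Proposition \ref{prop:fine} gives $\E\Delta\le Cn^{7/8}$, whence \eqref{eq:order}. It also shows, for fixed $\theta\in(0,1)$, that $f_{\eta_0}(\X)\ge f_{\theta\sqrt n}(\X)-\sqrt\theta\,n$ with probability at least $1-C\sqrt\theta$. Apply Proposition \ref{prop:coarse} and let $\theta\to0$.
\end{proof}

\section{Universality of Logarithms of Polynomials}\label{sec:log}

We now prove \eqref{eq:key}, together with a substitute which holds without (AC).

\begin{thm}\label{thm:log}
Assume (L) and (ND), and let $P$ be a sequence of non-zero elements of $\mathcal V_d$.
\begin{itemize}
\item[(a)] For every $\theta>0$ there is an integer $s_0$ with the following property. For every $\varepsilon>0$, with probability at least $1-\theta-o(1)$, there is $\X'\in\mathbb R^{n\times\beta n}$ which differs from $\X$ in at most $s_0$ rows and satisfies $|\X'-\X|_\infty\le1$ and $\log|P(\X')|\ge\Lambda(P)-\varepsilon n$.
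\item[(b)] If (AC) holds, then $\frac1n(\log|P(\X)|-\Lambda(P))\to0$ in probability.
\end{itemize}
\end{thm}

\emph{Remark.} Applying (b) to $\Y$, we find for any two such sequences $P,P'$ that
\begin{equation}\label{eq:add}
\Lambda(PP')=\Lambda(P)+\Lambda(P')+o(n).
\end{equation}

Call a real matrix or vector \emph{moderate} if its coordinates are at most $n^2$ in modulus. The matrix $\X$ is moderate with probability $1-O(n^{-2})$. In the rest of this section and in Appendix \ref{app:ball} we condition on this event. The entries remain independent, (ND) holds with $\kappa/2$, and (AC) is preserved. Corollary \ref{cor:N} remains valid, because the variable in \eqref{eq:order} is non-negative.

We use the following consequence of the maximum principle. If a polynomial has degree at most $D$ in a group of variables, then enlarging a polydisc by a factor $t\ge1$ in these variables increases the maximum modulus by a factor of at most $t^D$. In particular, if $q$ has degree at most $d$ in one row, then $[q]$ agrees up to a factor $n^C$ with the maximum of $|q|$ on any polydisc of radius $\rho$ with moderate center.

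We need two small ball estimates, which are proved in Appendix \ref{app:ball}. Write a row as $y=(y_1,\dots,y_n)$ with $y_k\in\mathbb R^\beta$. For $I\subset\{1,\dots,n\}$, let $W_I\subset\mathbb R^{\beta n}$ be spanned by the rows supported on $I$ and by the rows $(g(k)v)_{k\le n}$, where $v\in\mathbb R^\beta$ and $g$ is a real polynomial of degree less than $d$. Then $\dim W_I\le\beta(|I|+d)$.

\begin{lem}\label{lem:spread}
There are constants $C_0,c_0>0$ with the following property. Let $x$ be a row of $\X$, let $h$ be a measurable function, and let $m\ge1$ and $\sigma>0$. Suppose that for every $I$ with $|I|\le dm$ there is a polynomial $q$ of degree at most $d$ such that
\begin{itemize}
\item $[q]\ge\sigma$, and $|q(y)|\le h(y)$ for all moderate $y$;
\item $[\partial_wq]\le n^{-C_0}[q]$ for all $w$ in some orthonormal basis of $W_I$.
\end{itemize}
Then $\Pr\{h(x)<n^{-C_0}\sigma\}\le\e^{-c_0m}$.
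\end{lem}

\begin{lem}\label{lem:basic}
If $q\ne0$ has total degree at most $l$ in the coordinates of $\X$, then
$$\Pr\{|q(\X)|<\tfrac12n^{-5l}\e^{-l\varepsilon n}[q]\}\le l\,\pi_n(l,\varepsilon).$$
\end{lem}

For a set $S$ of rows, define $N_S(\A,t)$ like $N(\A,t)$, but with $\Z$ vanishing outside the rows in $S$. Put $N_S(\A)=N_S(\A,\rho)$. It is positive exactly when $P$ does not become the zero polynomial after the rows of $\A$ outside $S$ are substituted. In that case define, for $i\in S$, the \emph{loss}
$$a_i(\A)=\log\frac{N_S(\A)}{N_{S\setminus\{i\}}(\A)}\in[0,\infty].$$
If two moderate matrices $\A,\A'$ differ only in one row, which belongs to $S$, then
\begin{equation}\label{eq:rowlip}
N_S(\A')\le(3n^4)^dN_S(\A).
\end{equation}

\begin{lem}\label{lem:small}
If $N_S(\A)>0$, then
$$\sum_{i\in S}\min\{a_i(\A),1\}\le4\log\frac{N_S(\A,\e\rho)}{N_S(\A,\rho)} .$$
\end{lem}

\begin{proof}
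Let the maximum $N_S(\A)$ be attained at $\Z$. For $t\in\mathbb C^S$ put $u(t)=P(\A+\operatorname{diag}(t)\Z)/P(\A+\Z)$. Then $|u|\le1$ on the unit polydisc and $u(1,\dots,1)=1$. Let $\gamma_i=\re\partial_iu(1,\dots,1)$.

Fix all variables but $t_i$ at $1$. Then $1-\re u$ is a non-negative harmonic function on the unit disc, and its value at $0$ is at least $1-\e^{-a_i}$. By Harnack's inequality, its value at $t_i\in(0,1)$ is at least $\frac{1-t_i}{1+t_i}(1-\e^{-a_i})$. Letting $t_i\to1$, we get
$$\gamma_i\ge\tfrac12(1-\e^{-a_i})\ge\tfrac14\min\{a_i,1\}.$$
On the other hand, the three circles theorem gives
$$\log|u(\e^s,\dots,\e^s)|\le s\log\big(N_S(\A,\e\rho)/N_S(\A,\rho)\big),\qquad0\le s\le1 .$$
The derivative of the left-hand side at $s=0$ is $\sum_i\gamma_i$.
\end{proof}

Put $b_n=\log^6n$. Let $\A^{i,y}$ be the matrix $\A$ with its $i$th row replaced by $y$. Call $i\in S$ \emph{$m$-safe} at $\A$ if
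$$\Pr\{a_i(\A^{i,x})>b_n\}\le\e^{-c_0m},$$
where $x$ is distributed as the $i$th row of $\X$. This property does not depend on the $i$th row of $\A$.

\begin{lem}\label{lem:safe}
Let $\A$ be moderate, $N_S(\A)>0$ and $1\le m\le\log^2n$. Then all but at most $4d^2m$ elements of $S$ are $m$-safe at $\A$.
\end{lem}

\begin{proof}
Put $l=\beta d(m+1)$. Let $\Z\in\mathbb C^{n\times\beta n}$ and $\U\in\mathbb C^{n\times l}$ vanish outside the rows in $S$, and let $\V\in\mathbb C^{\beta n\times l}$. By Lemma \ref{lem:norm},
$$P(\A+\Z+\tau\U\V^T)=\sum_{j=0}^{dl}\tau^jH_j(\Z,\U,\V),$$
where $H_j$ is homogeneous of degree $j$ in $\U$ and in $\V$. Let $M_j$ be the maximum of $|H_j|$ for $|\Z|_\infty\le\rho$ and $|\U|_\infty,|\V|_\infty\le1$. Thus $M_0=N_S(\A)$ and $M_{dl+1}=0$. Let $\Gamma=n^{C_1m}$, with $C_1$ chosen below, and fix $j$ maximizing $\Gamma^jM_j$. Then
\begin{equation}\label{eq:gap}
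M_j\ge\Gamma^{-dl}N_S(\A),\qquad M_{j+1}\le M_j/\Gamma .
\end{equation}
Fix $\Z_0,\V_0$ at which $M_j$ is attained. The polynomial $H_j(\Z_0,\cdot,\V_0)$ has at most $n^{2j}$ monomials, so one of them has a coefficient of modulus at least $n^{-2j}M_j$. Let $S_0$ be the set of rows occurring in this monomial; then $|S_0|\le dl\le4d^2m$. By Cauchy's inequality there is $\U_0$, vanishing outside $S_0$, with
$$|\U_0|_\infty\le1,\qquad|H_j(\Z_0,\U_0,\V_0)|\ge n^{-2j}M_j .$$
We show that every $i\in S\setminus S_0$ is $m$-safe, by checking the hypotheses of Lemma \ref{lem:spread}.

Let $|I|\le dm$. Let the columns of $\V_I\in\mathbb R^{\beta n\times l}$ be an orthonormal basis of $W_I$, completed by zeros. Put $\delta=n^{-C_0-2}$. The coefficient of $t^j$ in $H_j(\Z_0,\U_0,\V_I+t\V_0)$ is $H_j(\Z_0,\U_0,\V_0)$. Hence for some $|t|=\delta$ the matrix $\V=\V_I+t\V_0$ satisfies $|H_j(\Z_0,\U_0,\V)|\ge(\delta/n^2)^jM_j$. Let $A_i$ be the $i$th row of $\A$, and define
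$$q(y)=H_j(\Z_0^{i,\,y-A_i},\U_0,\V).$$
This polynomial has degree at most $d$, and
\begin{equation}\label{eq:qlow}
[q]\ge\sigma:=n^{-C}(\delta/n^2)^jM_j .
\end{equation}

Let $v$ be the $k$th column of $\V$. Differentiating the expansion of $P$ with respect to $U_{ik}$ gives
$$\partial_vq(y)=\frac{\partial H_{j+1}}{\partial U_{ik}}(\Z_0^{i,\,y-A_i},\U_0,\V).$$
The $i$th row of $\U_0$ vanishes and $|\V|_\infty\le2$. So Cauchy's inequality bounds this by $2^{j+1}M_{j+1}$ for $|y-A_i|_\infty\le\rho$. By \eqref{eq:gap} and \eqref{eq:qlow}, we obtain $[\partial_vq]\le\delta[q]$ if $C_1$ is large enough. The $k$th column $w$ of $\V_I$ satisfies $|w-v|_\infty\le\delta$. Therefore
$$[\partial_wq]\le\delta(1+\beta nd)[q]\le n^{-C_0}[q].$$

Finally, $q(y)$ is the coefficient of $\tau^j$ in $P(\A^{i,y}+\Z_0^{i,0}+\tau\U_0\V^T)$. For $|\tau|=\rho/(2n^2)$, the matrix added to $\A^{i,y}$ vanishes outside $S\setminus\{i\}$ and has coordinates of modulus at most $\rho(1+1/n)$. Since $\deg P\le dn$,
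$$|q(y)|\le h(y):=\e^d(2n^4)^{dl}N_{S\setminus\{i\}}(\A^{i,y}).$$
Lemma \ref{lem:spread} and \eqref{eq:gap} now show that $N_{S\setminus\{i\}}(\A^{i,x})\ge n^{-Cm^2}N_S(\A)$ with probability at least $1-\e^{-c_0m}$. On this event \eqref{eq:rowlip} gives $a_i(\A^{i,x})\le Cm^2\log n\le b_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Fix an integer $s_0\ge48d^2$. We expose the rows of $\X$ one at a time, until $s_0$ rows remain or a step fails in the sense defined below. Each choice of a row depends only on the rows already exposed. Hence the other rows remain conditionally independent with their original laws.

Let $S$ be the set of unexposed rows, with $s=|S|>s_0$, and suppose that $N_S(\X)>0$. This holds at the start. Let $\Pr_S$ and $\mathbf E_S$ refer to conditioning on the exposed rows, write $a_i=a_i(\X)$, and put
$$m=m(s)=\big\lfloor\min\{s/(48d^2),\log^2n\}\big\rfloor .$$
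By Lemma \ref{lem:safe}, $\sum_{i\in S}\Pr_S\{i\text{ is not $m$-safe at }\X\}\le4d^2m$. Apply \eqref{eq:order} to the element of $\mathcal V_d$ obtained by substituting the exposed rows in $P$. With Lemma \ref{lem:small} this gives $\sum_{i\in S}\mathbf E_S\min\{a_i,1\}\le Cn^{7/8}\log n$. For some $i$, neither term exceeds three times its average. So we may choose the least $i\in S$ with
\begin{equation}\label{eq:choice}
{\Pr}_S\{i\text{ is not $m$-safe at }\X\}\le\frac{12d^2m}s\le\frac14,\qquad
\mathbf E_S\min\{a_i,1\}\le\frac{Cn^{7/8}\log n}s .
\end{equation}
Expose this row and call it $x$. We say that the step \emph{fails} if $\Pr_S\{a_i>b_n\mid x\}>\frac12$.

Safety of $i$ does not depend on $x$. Hence failure implies $\Pr_S\{a_i>b_n,\ i\text{ is $m$-safe}\mid x\}>\frac14$. The mean of this conditional probability is at most $\e^{-c_0m}$. So the step fails with conditional probability at most $4\e^{-c_0m}$.

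Suppose that the step does not fail. Then $a_i$ is finite with positive probability, so $N_{S\setminus\{i\}}(\X)>0$ and the procedure can continue. Given $x$, the loss $a_i$ is a function of the remaining rows. It has a median of at most $b_n$, and by \eqref{eq:rowlip} each row changes it by at most $C\log n$. Put $b_n'=\sqrt n\log^2n$. The bounded differences inequality \cite{BLM} gives $\mathbf E_S\{(a_i-b_n')_+\mid x\}\le1/n$. Since
$$a_i\le b_n\min\{a_i,1\}+b_n'\,\mathbb I\{a_i>b_n\}+(a_i-b_n')_+ ,$$
we obtain from \eqref{eq:choice}
$$\mathbf E_S\,a_i\,\mathbb I\{\text{the step does not fail}\}\le\frac{Cn^{7/8}\log^7n}s+b_n'\Big(\frac{Cm}s+\e^{-c_0m}\Big)+\frac1n .$$

Now sum over $s_0<s\le n$. The probability that some step fails is at most $C\e^{-cs_0}+o(1)$. The expected sum of the losses at the steps which do not fail is at most $Cn^{7/8}\log^8n=o(n)$. The losses telescope. By Markov's inequality and Corollary \ref{cor:N}, for every $\varepsilon>0$, with probability at least $1-C\e^{-cs_0}-o(1)$ we reach a set $S$ with
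\begin{equation}\label{eq:last}
|S|=s_0,\qquad\log N_S(\X)\ge\Lambda(P)-\varepsilon n/2 .
\end{equation}

Let $q$ be $P$ as a polynomial in these last rows. Its degree is at most $l=ds_0$, so it has at most $n^{Cs_0}$ monomials. Each Taylor coefficient of $q$ at $\X$ is bounded by a constant depending on $l$ times the maximum of $|q|$ on the real cube of radius $1$ about $\X$. To see this, restrict to the at most $l$ variables of the monomial and use the equivalence of norms in finite dimension. Thus \eqref{eq:last} implies (a).

We also have $N_S(\X)\le n^{Cs_0}[q]$. Apply Lemma \ref{lem:basic} to $q$, conditionally on the exposed rows and with $\varepsilon/(4l)$ in place of $\varepsilon$. Under (AC) we get
$$\Pr\{\log|P(\X)|<\Lambda(P)-\varepsilon n\}\le C\e^{-cs_0}+o(1).$$
As $s_0$ is arbitrary, this is the lower bound in (b). The upper bound follows from $\log|P|\le f_{\varepsilon\sqrt n}$ and Proposition \ref{prop:coarse}.
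\end{proof}

\section{Universality of Singular Value Distributions}

In this section $\X$ need not satisfy (ND) or (AC). We first obtain a weaker form of Theorem \ref{thm:log}\,(a).

\begin{lem}\label{lem:lowrank}
Assume (L), and let $P$ be a sequence of non-zero elements of $\mathcal V_d$. Fix a small $\varepsilon>0$ and put $\eta=\varepsilon\sqrt n$. With high probability there is $\X'\in\mathbb R^{n\times\beta n}$ which differs from $\X$ in at most $C\varepsilon n$ rows and satisfies
$$\|\X'-\X\|_1\le C\varepsilon n\eta,\qquad\log|P(\X')|\ge\Lambda(P)-C\varepsilon\log(1/\varepsilon)\,n .$$
\end{lem}

\begin{proof}
Normalize $P$ so that $\Lambda(P)=0$. Let $\psi=P(\X+\eta\,\cdot\,)$, with homogeneous parts $\psi_r$. By Proposition \ref{prop:coarse} for $\varepsilon$ and $\e\varepsilon$, with high probability
$$\sum_r\|\psi_r\|^2\ge\e^{-C\varepsilon n},\qquad\sum_r\e^{2r}\|\psi_r\|^2\le\e^{C\varepsilon n}.$$
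Let $k=\lceil C'\varepsilon n\rceil$ with a large constant $C'$. Then $\|\psi_r\|\ge\e^{-C\varepsilon n}$ for some $r\le k$. Each weight component of $\psi_r$ depends only on some $k\times k$ submatrix, and there are at most $\binom{2n}k^2$ such submatrices. By Lemma \ref{lem:norm}\,(i), the restriction $\chi$ of $\psi_r$ to one of them satisfies $\|\chi\|\ge\e^{-C\varepsilon\log(1/\varepsilon)n}$.

Let $\Z$ maximize $|\chi|$ among the real matrices supported on this submatrix with $\|\Z\|_2\le\sqrt k$. Then $\|\Z\|_1\le k$. Let $\G$ have independent standard real Gaussian coordinates on the submatrix. For $\chi$, the sum in \eqref{eq:iter} is $r!$ times the squared $L^2$ norm of the top Hermite component of $\chi(\G)$. Since $\E\|\G\|_2^{2r}\le(3k^2)^r$, homogeneity gives
$$\|\chi\|^2\le\frac{d^r}{r!}\E|\chi(\G)|^2\le\frac{(3dk)^r}{r!}|\chi(\Z)|^2\le\e^{3dk}|\chi(\Z)|^2 .$$
The number $\chi(\Z)$ is a coefficient of the polynomial $t\mapsto\psi(t\Z)$, whose degree is at most $dk$. By Bernstein's inequality for polynomials bounded on a segment, $|\psi(t\Z)|\ge3^{-dk}|\chi(\Z)|$ for some $t\in[-1,1]$. Take $\X'=\X+t\eta\Z$.
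\end{proof}

Let $\nu_\X$ be the empirical distribution of the $p$ singular values of $\F_\X$, that is, of the eigenvalues of $(\F_\X\F_\X^*)^{1/2}$.

\begin{thm}\label{thm:sv}
Assume (L), and let $\mathbb F$ be an admissible sequence. For every continuous function $f$ on $[0,\infty]$ and every $\varepsilon>0$,
$$\lim_{n\to\infty}\Pr\Big\{\F_\X\text{ is defined and }\Big|\int f\,d\nu_\X-\int f\,d\nu_\Y\Big|>\varepsilon\Big\}=0 .$$
\end{thm}

\begin{proof}
For $t>0$ let $\varphi_t(s)=\log\frac{1+ts^2}{1+s^2}=\log(1+(t-1)y)$, where $y=s^2/(1+s^2)$. Differentiating in $t$ at $t=1$, we see that the closed span of these functions and the constants contains all polynomials in $y$. Hence it is $C[0,\infty]$, and it suffices to treat $f=\varphi_t$.

Put $R_t=|Q|^{2d}\det(\I+t\,\mathbb F\mathbb F^*)$. By the Cauchy--Binet formula and Lemma \ref{lem:minors}, this is a non-zero element of $\mathcal P_{2d^2}$. Moreover, $p\int\varphi_t\,d\nu_\X=\log(R_t/R_1)(\X)$.

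Take $\X'$ from Lemma \ref{lem:lowrank} for $P=R_tR_1$, with a small parameter $\theta$ in place of $\varepsilon$. By \eqref{eq:lip} and Proposition \ref{prop:coarse}, with high probability both factors $R\in\{R_t,R_1\}$ satisfy $\log R(\X')\le\Lambda(R)+C\theta n$. The lower bound for their product and \eqref{eq:add} then give, for each factor,
$$|\log R(\X')-\Lambda(R)|\le C\theta\log(1/\theta)\,n .$$
If $Q(\X)\ne0$, we may move $\X'$ slightly towards $\X$ so that also $Q(\X')\ne0$. By \eqref{eq:rank}, $\F_\X-\F_{\X'}$ has rank at most $C\theta n$. By interlacing, the distribution functions of $\nu_\X$ and $\nu_{\X'}$ differ by at most $C\theta$. The total variation of $\varphi_t$ is $|\log t|$. Letting $\theta\to0$, we conclude that
$$\int\varphi_t\,d\nu_\X-\frac{\Lambda(R_t)-\Lambda(R_1)}p\to0$$
in probability on the event $Q(\X)\ne0$. The same holds for $\Y$, and the theorem follows.
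\end{proof}

\section{Universality of Eigenvalue Distributions}

Now let $\F_\X$ be a $p\times p$ matrix, with empirical eigenvalue distribution $\mu_\X$. Since no tightness is assumed, we work on the Riemann sphere.

\begin{defn}
The eigenvalue distribution of $\mathbb F$ is \emph{universal} if $\F_\X$ is defined with high probability and $\int f\,d\mu_\X-\int f\,d\mu_\Y\to0$ in probability for every continuous function $f$ on $\mathbb C\cup\{\infty\}$.
\end{defn}

If the measures $\mu_\Y$ are tight in probability on $\mathbb C$, the convergence extends to all bounded continuous $f$ on $\mathbb C$. We use the following form of the replacement principle of Tao and Vu \cite[Theorem 2.1]{TV}.

\begin{lem}\label{lem:repl}
Suppose that $\F_\X$ is defined with high probability and that, for almost every $\alpha\in\mathbb C$,
\begin{equation}\label{eq:det}
\tfrac1n\log|\det(\F_\X-\alpha\I)|-\tfrac1n\log|\det(\F_\Y-\alpha\I)|\to0\quad\text{in probability}.
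\end{equation}
Then the eigenvalue distribution of $\mathbb F$ is universal.
\end{lem}

\begin{proof}
Put
$$w(\alpha)=\int\log\frac{|\alpha-\lambda|}{\sqrt{1+|\lambda|^2}}\,d(\mu_\X-\mu_\Y)(\lambda),$$
and $w=0$ if $\F_\X$ is not defined. For any disc $D$ the kernel is bounded in $L^2(D)$, uniformly in $\lambda$. Hence so is $w$. By \eqref{eq:det}, $w(\alpha)-w(\alpha')\to0$ in probability for almost all $(\alpha,\alpha')$. Uniform integrability gives $\E\int_D\int_D|w(\alpha)-w(\alpha')|\,d\alpha\,d\alpha'\to0$. For $f\in C_c^\infty(D)$ and almost every $\alpha'$,
$$\int f\,d(\mu_\X-\mu_\Y)=\frac1{2\pi}\int_D\Delta f(\alpha)\,(w(\alpha)-w(\alpha'))\,d\alpha .$$
Averaging over $\alpha'\in D$ proves the claim for such $f$. These functions and the constants span a dense subspace.
\end{proof}

\begin{thm}\label{thm:ev}
Assume (L) and (ND). The following statements are equivalent.
\begin{itemize}
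\item[(i)] Condition (AC) holds.
\item[(ii)] Every admissible sequence of square matrix-valued functions has a universal eigenvalue distribution.
\item[(iii)] Every sequence of polynomial expressions of bounded length in $\X$, $\X^*$ and deterministic $n\times n$ matrices of operator norm at most $1$ has a universal eigenvalue distribution.
\end{itemize}
\end{thm}

\begin{proof}
Assume (i). By Lemma \ref{lem:minors}, $R_\alpha=Q^d\det(\mathbb F-\alpha\I)$ belongs to $\mathcal P_{d^2}$. For each $n$ it is the zero polynomial for at most $p$ values of $\alpha$. Fix $\alpha$ outside the resulting countable set. Apply Theorem \ref{thm:log}\,(b) to $Q$ and $R_\alpha$, at both $\X$ and $\Y$. This shows that $Q(\X)\ne0$ with high probability and that \eqref{eq:det} holds. Lemma \ref{lem:repl} gives (ii).

The expressions in (iii) are admissible by Lemma \ref{lem:expr} below, so (ii) implies (iii).

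Suppose that (i) fails. Then there are $l,\varepsilon,\theta>0$, indices $j,k$ depending on $n$, and polynomials $q_n$ of degree at most $l$ with $[q_n]=1$, such that
$$\Pr\{|q_n(X_{jk})|\le\e^{-\varepsilon n}\}\ge\theta\qquad\text{for infinitely many }n .$$
Let $\mathbf e_{ab}$ be the matrix units, let $\J=\sum_{a<n}\mathbf e_{a,a+1}$, and consider the familiar perturbation of a Jordan block
$$\F_\X=\J+q_n(X_{jk})\,\mathbf e_{n1}.$$
It is an expression as in (iii), because $X_{jk}\mathbf e_{11}=\mathbf e_{1j}\X\mathbf e_{k1}$. Its eigenvalues are the $n$th roots of $q_n(X_{jk})$. For infinitely many $n$ they all have modulus at most $\e^{-\varepsilon}$ with probability at least $\theta$. But $|q_n(Y_{jk})|^{1/n}\to1$ in probability. Hence (iii) fails.
\end{proof}

For a particular function, (AC) need not be necessary, as the circular law shows. The next theorem allows arbitrary discrete entries. Its hypothesis \eqref{eq:subexp} follows from conditions $(C0)$ and $(C1)$ of \cite{GKT}, which give polynomial bounds.

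\begin{thm}\label{thm:ev2}
Assume (L) and (ND). Let $\mathbb F$ be an admissible sequence of square matrix-valued functions such that $\F_\X$ is defined with high probability. Suppose that for almost every $\alpha$, and for $\F=\F_\X$ and $\F=\F_\Y$, the extreme singular values satisfy
\begin{equation}\label{eq:subexp}
\tfrac1n\log s_{\max}(\F-\alpha\I)\to0,\qquad\tfrac1n\log s_{\min}(\F-\alpha\I)\to0\qquad\text{in probability}.
\end{equation}
Then the eigenvalue distribution of $\mathbb F$ is universal.
\end{thm}

\begin{proof}
Fix such an $\alpha$. For $j\in\{0,1,p-1,p\}$, let $R_j$ be $|Q|^{2d}$ times the sum of the squared moduli of the minors of order $j$ of $\mathbb F-\alpha\I$. These are non-zero elements of $\mathcal P_{2d^2}$. In terms of the singular values $s_k$ of $\mathbb F-\alpha\I$,
$$R_1/R_0=\sum_ks_k^2,\qquad R_{p-1}/R_p=\sum_ks_k^{-2},\qquad R_p/R_0=\prod_ks_k^2 .$$
Fix $\theta>0$, take $s_0$ from Theorem \ref{thm:log}\,(a) for the product of the four polynomials, and let $\varepsilon>0$. The following holds with probability at least $1-\theta-o(1)$. The matrix $\X'$ of that theorem satisfies $\|\X'-\X\|_1\le s_0\sqrt{2n}$. By \eqref{eq:lip} and Proposition \ref{prop:coarse}, $\log R_j(\X')\le\Lambda(R_j)+C\varepsilon n$ for each $j$. By \eqref{eq:add}, the lower bound for the product gives matching lower bounds. Theorem \ref{thm:log}\,(b) for $\Y$ then yields
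$$|\log R_j(\X')-\log R_j(\Y)|\le C\varepsilon n .$$
In particular $Q(\X')\ne0$, and $\log|\det(\F_{\X'}-\alpha\I)|$ is within $C\varepsilon n$ of $\log|\det(\F_\Y-\alpha\I)|$. By \eqref{eq:subexp}, all singular values of $\F_{\X'}-\alpha\I$ and of $\F_\X-\alpha\I$ lie between $\e^{-C\varepsilon n}$ and $\e^{C\varepsilon n}$. These two matrices differ by rank at most $ds_0$. By interlacing, the logarithms of the moduli of their determinants differ by at most $Cs_0\varepsilon n$. Letting $\varepsilon\to0$ and then $\theta\to0$ proves \eqref{eq:det}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Rational Expressions with Deterministic Coefficients}

A \emph{rational expression} is formed from $\X$ and deterministic complex matrices of compatible sizes by sums, products, adjoints, transposes and inverses. Its \emph{length} is the number of operations. We require that it can be evaluated at one point of $\mathbb K^{n\times n}$ at least. Blocks of $\X$ are rational expressions, so expressions in several independent rectangular matrices are included.

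\begin{lem}\label{lem:expr}
A rational expression is admissible, of an order depending only on its length. The denominator can be chosen to be non-zero exactly where the expression can be evaluated.
\end{lem}

\begin{proof}
Constants and $\X$ itself are admissible of order $1$, with $Q=1$. Adjoints and transposes preserve the order. For sums and products, multiply the denominators; the constants in \eqref{eq:rank} add. For the inverse of a function $\mathbb F$ of order $d$, take the denominator $Q^{d+1}\det\mathbb F$. By Lemma \ref{lem:minors} and Cramer's rule, it and the corresponding numerators lie in $\mathcal P_{d^2+d}$. It is non-zero exactly where $Q\ne0$ and $\mathbb F$ is invertible. The rank condition follows from $\A^{-1}-\B^{-1}=\A^{-1}(\B-\A)\B^{-1}$.
\end{proof}

Combining this with Remark \ref{rem:cond} and Theorems \ref{thm:sv} and \ref{thm:ev}, we obtain the following result.

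\begin{cor}
Let the entries of $\X$ be copies of a fixed centered variable $\xi\in\mathbb K$ with finite, non-degenerate covariance. Consider all sequences of rational expressions of bounded length whose values have dimensions of order $n$.
\begin{itemize}
\item[(a)] The conclusion of Theorem \ref{thm:sv} holds for all of them.
\item[(b)] For $\mathbb K=\mathbb R$, all square ones have universal eigenvalue distributions if and only if $\xi$ has no atoms.
\item[(c)] For $\mathbb K=\mathbb C$, all square ones have universal eigenvalue distributions if and only if the law of $\xi$ gives mass zero to every proper real algebraic subset of the plane.
\end{itemize}
\end{cor}

This covers, for instance, $\A\X-\X\B$, $\X\A\X^*+\B$ and
$$\B+\prod_{q=1}^m(\X^{(2q-1)}+\A_{2q-1})(\X^{(2q)}+\A_{2q})^{-1},$$
with arbitrary deterministic coefficients. Whenever such a matrix has a limiting eigenvalue distribution in the Gaussian case, it has the same limit for every entry law as in (b) or (c).

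\subsection{The Role of the Assumptions}

\emph{The rank condition alone does not suffice.} Let $r(\A)$ be the least rank of $\A-\B$ over all matrices $\B$ with entries $\pm1$. Let $\mathbb F(\A)$ be the projection onto the first $r(\A)$ coordinates. Then \eqref{eq:rank} holds with $d=1$. For a matrix $\X$ of random signs we have $\F_\X=0$, whereas $\F_\Y=\I$ almost surely.

\emph{The lower bound in \eqref{eq:cov} cannot be omitted.} Let the diagonal entries of $\X$ be complex and the others real. Then $\im\X$ is a diagonal matrix, and its spectrum depends on the laws of the diagonal entries.

\emph{Condition (ND) cannot be omitted from Theorem \ref{thm:ev}.} Start with independent standard real Gaussian entries. In the first $\lceil\sqrt n\rceil$ rows, multiply each entry by $\exp(-n^{2/3})$ and add an independent symmetric variable of variance $1$ which is non-zero with probability $n^{-3}$. Then \eqref{eq:cov}, (L) and (AC) hold. With high probability, $\log|\det\X|\le-n^{7/6}+n\log n$. The function $\F_\X=\J+(n!)^{-1/2}\det(\X)\,\mathbf e_{n1}$ is admissible of order $1$, and its eigenvalues tend to $0$. Since $\E(\det\Y)^2\sim n!$, Theorem \ref{thm:log} shows that those of $\F_\Y$ approach the unit circle.

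\appendix
\section{Appendix}

\subsection{The Invariant Norm}\label{app:norm}

\begin{proof}[Proof of Lemma \ref{lem:norm}]
We use the classical decomposition of the polynomials on $\mathbb C^{n\times\beta n}$ under $GL_n\times GL_{\beta n}$; see \cite[Chapter 2]{Howe}. They form a direct sum of pairwise inequivalent irreducible modules $V_\lambda$, indexed by the partitions $\lambda$ with at most $n$ parts. The module $V_\lambda$ is generated by the product of the leading principal minors of orders $\lambda_1',\dots,\lambda'_{\lambda_1}$, where $\lambda'$ is the conjugate partition. This product has degree $\lambda_1$ in $Z_{11}$. The invariant space $\mathcal V_d$ is therefore a sum of modules $V_\lambda$ with $\lambda_1\le d$. By the Cauchy--Binet formula, these lie in the span of the products of $d$ minors. Conversely, a minor has degree at most $l$ along directions of rank $l$. This proves the first assertion.

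For $\M=(\M_0,\M_1)\in\mathbb C^{n\times(n+\beta n)}$ put $\widehat\psi(\M)=\det(\M_0)^d\,\psi(\M_0^{-1}\M_1)$. Up to sign, the minors of $\Z$ are the maximal minors of $(\I,\Z)$. So $\psi\mapsto\widehat\psi$ identifies $\mathcal V_d$ with the span of the products of $d$ maximal minors of $\M$. The group $GL_{n+\beta n}$ acts on this span by multiplying $\M$ from the right. Choose an inner product which is invariant under the unitary group, with $\|1\|=1$. The corresponding Lie algebra representation $\pi$ satisfies $\pi(\mathbf H)^*=\pi(\mathbf H^*)$.

Different weights correspond to different characters of the diagonal torus, which gives (i).

We have $\partial_\B=\pi\left(\begin{smallmatrix}0&\B\\0&0\end{smallmatrix}\right)$. If $\B$ has rank one and norm one, this block matrix equals $\frac12(\mathbf H_1+i\mathbf H_2)$, where $\mathbf H_1$ and $\mathbf H_2$ are unitarily conjugate to $\mathbf e_{11}-\mathbf e_{22}$. The commuting self-adjoint operators $\pi(\mathbf e_{aa})$ measure the degrees in the columns of $\M$, so their eigenvalues lie in $\{0,\dots,d\}$. Hence $\partial_\B$ has norm at most $d$. The singular value decomposition of a general $\B$ gives (ii).

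The adjoint of $\partial_{jk}$ is $\pi(\mathbf e_{n+k,j})$. Differentiating $\widehat\psi((\I,\Z)(\I+t\mathbf e_{n+k,j}))$ at $t=0$, we find
$$\partial_{jk}^*=d\,Z_{jk}-\sum_{a,b}Z_{ak}Z_{jb}\partial_{ab}.$$
Put $L_{aj}=\sum_kZ_{ak}\partial_{jk}$. On homogeneous polynomials of degree $r$ it follows that
$$\sum_{j,k}\partial_{jk}^*\partial_{jk}=(d+n)r-\sum_{a,j}L_{ja}L_{aj}.$$
The last sum is the Casimir operator of $\mathfrak{gl}_n$, which acts on $V_\lambda$ as $\sum_i\lambda_i(\lambda_i+n+1-2i)$. If $|\lambda|=r$ and $\lambda_1\le d$, the left-hand side thus acts on $V_\lambda$ as the scalar
$$\sum_i\lambda_i(d-\lambda_i)+\sum_i(2i-1)\lambda_i\ \ge\ \sum_{j=1}^d(\lambda_j')^2\ \ge\ \frac{r^2}d .$$
This proves (iii).
\end{proof}

\subsection{Small Ball Estimates}\label{app:ball}

Recall that $\X$ is conditioned to be moderate.

\begin{proof}[Proof of Lemma \ref{lem:spread}]
First let $q\ne0$ have degree at most $d$ and be exactly invariant under translations by $W_I$. We claim that there is a set $J$ of at most $d$ entries such that
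\begin{equation}\label{eq:claim}
\Pr\{|q(x)|\ge n^{-C_2}[q]\mid x_k,\ k\notin J\}\ge c .
\end{equation}

The homogeneous parts $q_r$ are invariant as well. Consider a partial derivative of order $r$ of $q_r$, and let $J$ be the set of entries it involves. If $|J|<r$, some entry $k\in J$ is differentiated at least twice. Let $g$ be the Lagrange polynomial equal to $1$ at $k$ and to $0$ on $J\setminus\{k\}$. Its degree is less than $d$, and $|g|\le n^d$ on $\{1,\dots,n\}$. Write $\partial_{k,v}$ for differentiation of the $k$th entry in a coordinate direction $v$. By invariance,
$$\partial_{k,v}\,q_r=-\sum_{k'\notin J}g(k')\,\partial_{k',v}\,q_r .$$
So some derivative of order $r$ involves $|J|+1$ entries and is smaller by a factor of at most $n^{d+1}$. Iterating, we find a monomial of $q_r$ which involves $r$ different entries and whose coefficient has modulus at least $n^{-d(d+1)}[q_r]$.

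Choose $r$ maximizing $R^r[q_r]$, where $R$ is a large fixed power of $n$, and let $J$ be the set of entries of the monomial just found. Then $[q_r]\ge R^{-d}[q]$, and the parts of degree greater than $r$ contribute at most $n^{C}[q_r]/R$ to $q(x)$. Put $\widetilde q=q_0+\dots+q_r$, fix the entries outside $J$, and take independent copies $x_k'$ for $k\in J$. Form the alternating sum of the $2^r$ values of $\widetilde q$ obtained by replacing some of the $x_k$, $k\in J$, by $x'_k$. All monomials which miss an entry of $J$ cancel. What remains is a multilinear form in the differences $x_k-x_k'$, with a coefficient of modulus at least $n^{-d(d+1)}[q_r]$.

Substitute these differences one at a time. By (ND), each substitution retains a fraction $c$ of the largest coefficient with probability at least $c$. All $2^r$ values have the same conditional law. Hence $|\widetilde q(x)|\ge cn^{-d(d+1)}[q_r]$ with conditional probability at least $c$. For $R$ large enough, \eqref{eq:claim} follows.

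Now let $q=q^I$ be as in the lemma. Let $\bar q^I$ be its composition with the orthogonal projection onto $W_I^\perp$. Integrate along the segment from a point to its projection, and use the bounds on $[\partial_wq^I]$. This shows that the coefficients of $q^I-\bar q^I$, and its values at moderate points, are at most $n^{C_3-C_0}[q^I]$ in modulus. Take $C_0=C_2+C_3+1$. Then $h(x)<n^{-C_0}\sigma$ implies, for every $I$, the event
$$B_I=\{|\bar q^I(x)|<n^{-C_2}[\bar q^I]\}.$$
This event does not depend on the entries in $I$. Put $I_1=\emptyset$ and $I_{a+1}=I_a\cup J_a$, where $J_a$ is the set in \eqref{eq:claim} for $\bar q^{I_a}$. The events $B_{I_b}$ with $b>a$ do not depend on the entries in $J_a$. Integrating over these entries first gives
$$\Pr\{B_{I_a}\cap\dots\cap B_{I_m}\}\le(1-c)\Pr\{B_{I_{a+1}}\cap\dots\cap B_{I_m}\}.$$
Thus $\Pr\{h(x)<n^{-C_0}\sigma\}\le(1-c)^m$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
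Give a monomial of degree $r$ with coefficient $\gamma$ the weight $n^{5r}|\gamma|$. Choose one of largest weight, and let $J$ be the set of its entries. Then $|J|\le l$ and $|\gamma|\ge n^{-5l}[q]$. Substituting moderate values for the entries outside $J$ changes the coefficient of this monomial by at most $|\gamma|\sum_{r\ge1}(2n^4/n^5)^r\le|\gamma|/2$.

Now substitute the entries in $J$ one at a time. At each step, regard the current polynomial as a polynomial in the other entries, with coefficients which are polynomials in the entry being substituted. One of these contains the currently largest coefficient. By the definition of $\pi_n$, the largest coefficient decreases by a factor of at most $\e^{\varepsilon n}$, except with conditional probability at most $\pi_n(l,\varepsilon)$. After at most $l$ steps only the number $q(\X)$ remains.
\end{proof}

\end{document}
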